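\documentclass[11pt,a4paper,leqno]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CB}{\mathbb{C}}
\newcommand{\HB}{\mathbb{H}}
\newcommand{\PB}{\mathbb{P}}
\newcommand{\TO}{\mathrm{TOP}/\mathrm{O}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{\bf Arc-analytic and curve-rational homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how much of the smooth structure of a compact Nash manifold is
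remembered by its semialgebraic arc-analytic functions. They are known to
determine the PL structure. We prove that, away from the prime $2$, they
determine nothing more: a homeomorphism whose smoothing invariant has odd
order is isotopic to one that becomes a Nash diffeomorphism after
blowings-up. In particular, the tangent bundle and the integral Pontryagin
classes are not arc-analytic invariants. At the prime $2$ we show that every
homotopy sphere of dimension at least $7$ that bounds a parallelizable
manifold is arc-analytically standard. Finally, each of the $28$ homotopy
$7$-spheres has a nonsingular rational model that is isomorphic to the round
sphere by curve-rational maps.
\end{abstract}

\section{Introduction}\label{sec-1}

Throughout, smooth means $C^\infty$, and manifolds have no boundary unless
this is indicated. A Nash manifold is a semialgebraic smooth submanifold of a
Euclidean space, and a Nash map is a smooth semialgebraic map. By Nash's
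theorem, every compact smooth manifold has a Nash structure, unique up to Nash
diffeomorphism.

Koll\'ar, Kucharz and Kurdyka \cite{KKK} call a function on a real algebraic
set \emph{curve-rational} if it is continuous and rational on each irreducible
algebraic curve. They prove that these are exactly the continuous hereditarily
rational functions. They also prove that such functions are semialgebraic and
\emph{arc-analytic} in the sense of \cite{Kur}, which means analytic along
every analytic arc. Functions of both kinds are analytic on arcs, yet need not
be differentiable. Our subject is the classification of manifolds up to the
homeomorphisms that they define.

The following is the Nash version of a notion due to Kuo \cite{Kuo}; see also
\cite{FS}.

\begin{definition}\label{def-bn}
A homeomorphism $h\colon M\to M'$ of Nash manifolds is a \emph{blow-Nash
homeomorphism} if there are finite compositions $\pi\colon Y\to M$ and
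$\pi'\colon Y'\to M'$ of blowings-up along closed Nash submanifolds, and a
Nash diffeomorphism $H\colon Y\to Y'$, such that $\pi'\circ H=h\circ\pi$.
\end{definition}

Germs of analytic arcs lift to blowings-up, so both $h$ and $h^{-1}$ are then
semialgebraic and arc-analytic.

\begin{example}\label{ex-cone}
Let $\psi$ be a Nash diffeomorphism of $S^{k-1}$ and let
$h(x)=|x|\,\psi(x/|x|)$, $h(0)=0$. If $\psi(-x)=-\psi(x)$, then $h$ lifts to
the blowing-up of the origin and is a blow-Nash homeomorphism. Otherwise $h$
fails to be analytic on some line through the origin. Thus the Alexander
trick, which makes exotic spheres PL standard, is not available for
arc-analytic maps.
\end{example}

By the semialgebraic Hauptvermutung of Shiota and Yokoi \cite{SY,Sh},
blow-Nash homeomorphic compact Nash manifolds are PL homeomorphic. The
arc-analytic classification therefore lies between the smooth one and the PL
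one. To locate it we use the smoothing invariant $\theta(g)$ of a
homeomorphism $g\colon M\to M'$. This is an element of the finite abelian
group $[M,\TO]$. In dimensions at least $5$ it vanishes precisely when $g$ is
isotopic to a diffeomorphism. Our main result says that only its $2$-primary
part can matter.

\begin{theorem}\label{th-odd}
Let $g\colon M\to M'$ be a homeomorphism of compact Nash manifolds of
dimension $n\geq5$. If $\theta(g)$ has odd order, then $g$ is isotopic to a
blow-Nash homeomorphism.
\end{theorem}

\begin{corollary}\label{cor-pont}
There exist blow-Nash homeomorphic compact Nash manifolds $M$, $M'$ such that
$M$ is stably parallelizable and $p_2(M')\neq0$ in $H^8(M';\Z)$.
\end{corollary}

For spheres we also obtain results at the prime $2$. Let $\Theta_n$ be the
group of homotopy $n$-spheres, and $bP_{n+1}$ the subgroup of those that bound
parallelizable manifolds \cite{KM}.

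\begin{theorem}\label{th-spheres}
Let $\Sigma$ be a Nash homotopy sphere of dimension $n\geq7$ whose class
belongs to $bP_{n+1}+2\Theta_n$. Then $\Sigma$ is blow-Nash homeomorphic to
$S^n$.
\end{theorem}

This covers all Brieskorn homotopy spheres, among them the Milnor and Kervaire
spheres. It completes the classification up to the first dimension in which
the smooth and PL categories differ.

\begin{corollary}\label{cor-seven}
For compact Nash manifolds $M$, $M'$ of dimension at most $7$, the following
are equivalent:
\begin{enumerate}[label=\normalfont(\alph*)]
\item $M$ and $M'$ are blow-Nash homeomorphic.
\item $M$ and $M'$ are PL homeomorphic.
\end{enumerate}
\end{corollary}

A map between real algebraic sets is called curve-rational if its components
are. A homeomorphism that is curve-rational in both directions is birational,
so one might expect it to be much more rigid. For smooth complex varieties it
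would be an isomorphism. In the real case it can still change the smooth
structure.

\begin{theorem}\label{th-rat}
Every homotopy $7$-sphere is diffeomorphic to a nonsingular real algebraic set
$X$ that admits a homeomorphism $h\colon X\to S^7$ which is a biregular
isomorphism outside finite sets. In particular, $X$ is rational over $\R$, and
$h$ identifies the rings of curve-rational functions on $X$ and on $S^7$.
\end{theorem}

Two questions are left open. We do not know whether all PL homeomorphic
compact Nash manifolds are blow-Nash homeomorphic; for spheres the undecided
part is $\Theta_n/(bP_{n+1}+2\Theta_n)$. Nor do we know whether
Theorem~\ref{th-odd} has a curve-rational analogue.

Blow-analytic homeomorphisms have mostly been studied as germs
\cite{Kuo,FKP,FS}, and we know of no earlier example of one between
nondiffeomorphic compact manifolds. The closest global results are those of
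Akbulut and Taylor \cite{AT} and Akbulut and King \cite{AK}. They make PL
manifolds into \emph{singular} algebraic sets, by means of a classifying space
for resolvable cone singularities. Our use of a classifying space is modelled
on theirs, but here the manifolds stay nonsingular and it is the map that has
to be resolved. Theorem~\ref{th-rat} rests on the construction of Gromoll and
Meyer \cite{GM}. The ideas of pulling it back by an equivariant map and of
comparing quotients through an equivariant section are taken from
\cite{DPR,Sp}. What we add is a choice of these data that makes the comparison
a birational homeomorphism.

The sections are arranged in the following way.

In Section~\ref{sec-2} we introduce \emph{admissible complexes}. Their cells
are weighted versions of the cone in Example~\ref{ex-cone}, and a map from $M$
to such a complex determines a new smooth structure on $M$.

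In Section~\ref{sec-3} we prove the key result, Theorem~\ref{th-key}. It says
that the smooth structures obtained in this way are blow-Nash homeomorphic to
the original one.

In Section~\ref{sec-4} we construct enough admissible complexes to obtain
Theorems~\ref{th-odd} and~\ref{th-spheres} and their corollaries.

Section~\ref{sec-5}, which is independent of the others, contains the proof of
Theorem~\ref{th-rat}.

\section{Admissible complexes}\label{sec-2}

\subsection{Smoothing theory}

A \emph{smoothing} of a smooth manifold $M$ is a second smooth structure
$\sigma$ on its underlying space; we write $M_\sigma$ for the resulting
manifold. Comparing the two vector bundle structures on the tangent
microbundle gives a class $\theta(\sigma)\in[M,\TO]$. For a homeomorphism
$g\colon M\to M'$, the class $\theta(g)$ is that of the smoothing pulled back
by $g$. We use the following facts from \cite[Essays~I, IV, V]{KS}.

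\begin{enumerate}[label=\normalfont(S\arabic*)]
\item The class $\theta$ is compatible with diffeomorphisms, with restriction
to open subsets, and with taking the product with a smooth manifold.
\item Let $M$ be compact, $\dim M\geq5$. Every class in $[M,\TO]$ comes from a
smoothing, and $\theta(\sigma)=\theta(\sigma')$ if and only if the identity
$M_\sigma\to M_{\sigma'}$ is topologically isotopic to a diffeomorphism.
\item $\TO$ is a connected infinite loop space with finite homotopy groups.
Its only nonzero homotopy group in degrees at most $6$ is $\pi_3=\Z/2$. For
$k\geq5$, the assignment $\theta(\sigma)\mapsto S^k_\sigma$ identifies
$\pi_k(\TO)$ with $\Theta_k$.
\end{enumerate}

An orientation-preserving diffeomorphism $\psi$ of $S^{k-1}$ defines a twisted
sphere $\Sigma_\psi=D^k\cup_\psi D^k$. For $k\geq7$, the map
$\psi\mapsto\Sigma_\psi$ is a homomorphism onto $\Theta_k$, and $\psi$ can be
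isotoped to have support in a ball.

\subsection{Weighted cones}

Write $\R^k=\R^a\times\R^b$ with $a\geq2$, $b\geq0$, and let
$\iota(x,y)=(-x,y)$. We use the weighted polar coordinates
\[
S^{k-1}\times(0,\infty)\cong\R^k\setminus\{0\},\qquad
((x,y),r)\mapsto(rx,r^2y).
\]
The \emph{weighted cone} of a homeomorphism $\psi$ of $S^{k-1}$ is the
homeomorphism $\chi$ of $\R^k$ that fixes $0$ and equals $\psi\times\id$ in
these coordinates.

Let $\nu\colon N\to\R^k$ be the blowing-up of the origin, followed, if $b>0$,
by the blowing-up of the subspace $\PB(\R^a\times0)$ of the exceptional
divisor. Let $P\subset S^{k-1}$ be the complement of the fixed set of $\iota$.

\begin{lemma}\label{lem-chart}
The quotient $N^\circ$ of $P\times\R$ by $(z,r)\sim(\iota z,-r)$ is an open
subset of $N$, on which $\nu((x,y),r)=(rx,r^2y)$. It meets $\nu^{-1}(0)$ in
the smooth hypersurface $r=0$. For compact $K\subset P$, the image of
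$K\times\R$ is closed in $N$.
\end{lemma}

\begin{proof}
Near the directions with $x\neq0$, the first blowing-up is given by
$(\xi,w,t)\mapsto(t\xi,tw)$, where $\xi\in S^{a-1}$ and
$(\xi,w,t)\sim(-\xi,-w,-t)$. The second center is $t=w=0$. In the chart
$w=tu$ we get $\nu(\xi,u,t)=(t\xi,t^2u)$ with $(\xi,u,t)\sim(-\xi,u,-t)$. Now
substitute $\xi=x/|x|$, $u=y/|x|^2$, $t=r|x|$. The last assertion holds
because $K\times\R\to\R^k$ is proper.
\end{proof}

In particular, suppose that $\psi$ commutes with $\iota$ and is the identity
near the fixed set. Then $\chi$ lifts to a homeomorphism $\hat\chi$ of $N$,
equal to $\psi\times\id$ on $N^\circ$ and to the identity near
$N\setminus N^\circ$. It preserves each of the one or two smooth divisors
that make up $\nu^{-1}(0)$.

\subsection{Structures and their smoothings}

The next definition is recursive. It introduces at the same time spaces
$T_j$, structures $\fs$ on smooth manifolds $M$, each with an underlying map
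$M\to T_j$, and smoothings $\sigma(\fs)$ of $M$. At every stage, structures
can be restricted to open subsets, glued, transported by diffeomorphisms, and
pulled back along projections $F\times M\to M$. The smoothing $\sigma(\fs)$
commutes with these operations, the last one giving $F\times M_{\sigma(\fs)}$.
A structure is \emph{trivial} if its underlying map is constant, equal to the
base point $T_0$. There is only one such structure, and its smoothing is the
given smooth structure.

\begin{definition}\label{def-adm}
Let $T_0$ be a point. Each manifold has one $T_0$-structure, the trivial one.

A \emph{cell datum} over $T_{j-1}$ consists of a splitting
$\R^k=\R^a\times\R^b$ as above, with $k\geq7$, and
\begin{enumerate}[label=\normalfont(\alph*)]
\item an $\iota$-invariant $T_{j-1}$-structure $\fa$ on $S^{k-1}$, trivial
near the fixed set of $\iota$;
\item a diffeomorphism $\psi\colon S^{k-1}_{\sigma(\fa)}\to S^{k-1}$ that
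commutes with $\iota$ and is the identity near the fixed set.
\end{enumerate}
Compactify $\R^k$ to a disc by adding the sphere $r=\infty$. Attach this disc
to $T_{j-1}$ by the map underlying $\fa$, and call the result
$T_j=T_{j-1}\cup\R^k$. Letting $r$ increase to $\infty$ gives a deformation
retraction $r_j\colon T_j\setminus\{0\}\to T_{j-1}$.

A \emph{$T_j$-structure} $\fs$ on $M$ consists of
\begin{enumerate}[label=\normalfont(\arabic*)]
\item a continuous map $f\colon M\to T_j$ such that $Z=f^{-1}(0)$ is a smooth
submanifold;
\item a germ along $Z$ of a smooth retraction $p$ onto $Z$, such that $(p,f)$
is a germ of diffeomorphism $(M,Z)\to(Z\times\R^k,Z\times0)$;
\item a $T_{j-1}$-structure $\fs'$ on $M\setminus Z$ with underlying map
$r_j\circ f$, which near $Z$ is the pullback of $\fa$ by the projection
$Z\times S^{k-1}\times(0,\infty)\to S^{k-1}$.
\end{enumerate}
The smoothing $\sigma(\fs)$ equals $\sigma(\fs')$ on $M\setminus Z$. Near $Z$
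it is defined by declaring $(p,\chi\circ f)$ to be a diffeomorphism, where
$\chi$ is the weighted cone of $\psi$. The two prescriptions agree by (b)
and~(3).

A space $T=T_j$ built in finitely many such steps is called an
\emph{admissible complex}.
\end{definition}

An admissible complex is simply connected and has the homotopy type of a
finite CW complex. A $T_{j-1}$-structure is also a $T_j$-structure, with
$Z=\varnothing$.

The following lemma is a form of transversality for maps to cell complexes;
compare \cite[Chapter~VII]{BRS}.

\begin{lemma}\label{lem-trans}
Let $M$ be a smooth manifold, $A\subset M$ a closed subset, and
$f\colon M\to T_j$ a continuous map which near $A$ underlies a
$T_j$-structure. Then $f$ is homotopic, relative to a neighborhood of $A$, to
the underlying map of a $T_j$-structure on $M$ that agrees with the given one
near $A$.
\end{lemma}

\begin{proof}
We argue by induction on $j$, the case $j=0$ being empty. By ordinary relative
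transversality, we may assume that $f$ is a smooth submersion near
$Z=f^{-1}(0)$. Extend the retraction given near $A\cap Z$ to a germ of smooth
retraction onto $Z$. Condition (3) then defines a $T_j$-structure near $Z$,
which agrees with the given one near $A\cap Z$. So we have a structure on an
open neighborhood $U$ of $A\cup Z$.

Choose closed neighborhoods $B_0\subset\operatorname{int}B_1\subset
B_1\subset U$ of $A\cup Z$. Using the deformation retraction, deform $f$
outside $B_0$ so that it takes values in $T_{j-1}$ outside
$\operatorname{int}B_1$. This changes neither $Z$, nor the germ of $f$ along
$Z$, nor $r_j\circ f$. Hence $f$ still underlies a structure on $U$. Apply the
induction hypothesis to $r_j\circ f$ on $M\setminus Z$, relative to
$B_1\setminus Z$. Take the resulting map outside $B_1$ and keep $f$ on $B_1$.
Together with the resulting $T_{j-1}$-structure, this is the required
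structure.
\end{proof}

\begin{proposition}\label{prop-class}
For every admissible complex $T$ there is a map $c\colon T\to\TO$, unique up
to homotopy, such that
\[
\theta(\sigma(\fs))=[c\circ f]
\]
for each $T$-structure $\fs$ with underlying map $f$. The map for $T_j$
restricts, up to homotopy, to the map for $T_{j-1}$.
\end{proposition}

\begin{proof}
Choose an open subset $W$ of a Euclidean space with a homotopy equivalence
$w\colon W\to T$. By Lemma~\ref{lem-trans}, we may assume that $w$ underlies a
structure $\fs_W$. The equation $[c\circ w]=\theta(\sigma(\fs_W))$ determines
$c$.

Let $\fs$ be a structure on $M$ with underlying map $f$. Choose a smooth map
$s\colon M\to W$ with $w\circ s\simeq f$, and let $E\subset M\times W$ be an
open tubular neighborhood of its graph. The pullbacks of $\fs$ and $\fs_W$ to
$E$ have homotopic underlying maps. By Lemma~\ref{lem-trans}, there is a
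structure on $E\times\R$ that is pulled back from the first on
$E\times(-\infty,0)$ and from the second on $E\times(1,\infty)$. By (S1), the
two smoothings of $E$ have the same invariant. Restricting to the graph gives
$\theta(\sigma(\fs))=[c\circ w\circ s]=[c\circ f]$. The last assertion follows
from uniqueness.
\end{proof}

\section{Passing to Nash maps}\label{sec-3}

\subsection{The key result}

\begin{theorem}\label{th-key}
Let $g\colon M\to M'$ be a homeomorphism of compact Nash manifolds of
dimension at least $5$. Suppose that $\theta(g)$ factors, up to homotopy,
through the map $c\colon T\to\TO$ of some admissible complex $T$. Then $g$ is
isotopic to a blow-Nash homeomorphism.
\end{theorem}

We shall remove the cells of $T$ one at a time by blowing up, until $g$
becomes a diffeomorphism. An arbitrary Nash approximation of that
diffeomorphism would not descend to $M$. We therefore keep track of the fibers
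of the exceptional divisors.

\subsection{Marked manifolds}

\begin{definition}\label{def-mark}
A \emph{marking} of a smooth manifold $Y$ is a finite family of closed smooth
hypersurfaces $E_i$ with normal crossings, together with smooth maps
$q_i\colon E_i\to Z_i$ to manifolds, subject to the following condition. For a
set of indices $I$, put $E_I=\bigcap_{i\in I}E_i$ and
$q_I=(q_i|_{E_I})_{i\in I}$.
\begin{enumerate}[label=\normalfont($*$)]
\item The map $q_I$ has locally constant rank. Near each point of $E_I$, the
bundle $\ker dq_I$ is spanned by restrictions of vector fields on $Y$ which,
for every $i\in I$, lie in $\ker dq_i\subset TE_i$ along $E_i$.
\end{enumerate}
The marking is \emph{Nash} if $Y$ and all $E_i$, $Z_i$, $q_i$ are Nash. Given
markings of $Y$ and $Y'$ with the same targets $Z_i$, a homeomorphism
$g\colon Y\to Y'$ is \emph{marked} if $g(E_i)=E_i'$ and $q_i'\circ g=q_i$ for
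all $i$. A \emph{marked isotopy} is an isotopy through marked homeomorphisms.
\end{definition}

We need two facts about a compact Nash manifold $S$ and a finite union
$\Delta\subset S$ of closed nonsingular Nash hypersurfaces with normal
crossings. First, a function on $\Delta$ that is Nash on each of these
hypersurfaces extends to a Nash function on $S$ \cite{BFR}. Second, the ideal
sheaf of each hypersurface is generated by finitely many global Nash functions
\cite{CRS}. Products of such generators generate the ideal of smooth functions
vanishing on $\Delta$. Approximating the coefficients by polynomials, we
obtain:
\begin{enumerate}[label=\normalfont(N)]
\item A smooth function on $S$ that is Nash on each hypersurface of $\Delta$
is a $C^\infty$ limit of Nash functions that agree with it on $\Delta$.
\end{enumerate}

\begin{lemma}\label{lem-nash}
Let $Y$, $Y'$ be compact Nash manifolds with Nash markings. Every marked
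diffeomorphism $g\colon Y\to Y'$ is joined to a Nash diffeomorphism by a
smooth marked isotopy.
\end{lemma}

\begin{proof}
We make $g$ Nash on the sets $E_I$ one at a time, in order of decreasing
$|I|$, ending with $E_\varnothing=Y$. Fix $I$ and put
\[
S=E_I,\qquad S'=E_I'\subset\R^m,\qquad
\Delta=\bigcup_{l\notin I}(S\cap E_l).
\]
The map $g$ is already Nash on each $S\cap E_l$ with $l\notin I$.

Consider the semialgebraic set
\[
Q=\{(s,s')\in S\times S' : q_I(s)=q_I'(s')\}.
\]
The diffeomorphism $\id\times g$ identifies $Q$ with the fiber product of
$q_I$ with itself. By the constant rank theorem, near the graph of $g|_S$ the
set $Q$ is a smooth, hence Nash, submanifold, and its projection to $S$ is a
submersion. For $v\in\R^m$ close to $g(s)$, let $R(s,v)$ be the orthogonal
projection of $v$ to the part of the fiber $Q_s$ near $g(s)$. The map $R$ is
Nash near the graph.

By (N), there is a Nash map $G\colon S\to\R^m$ that is $C^1$ close to $g|_S$
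and equal to it on $\Delta$. Then
\[
g_t(s)=R\bigl(s,(1-t)g(s)+tG(s)\bigr),\qquad 0\leq t\leq1,
\]
are diffeomorphisms $S\to S'$, and $g_1$ is Nash. The isotopy
$g^{-1}\circ g_t$ of $S$ preserves $q_I$ and fixes $\Delta$ pointwise. It is
thus generated by a time-dependent section $\xi_t$ of $\ker dq_I$ that
vanishes on $\Delta$.

Near a point of $S$ we can write
\[
\xi_t=\Bigl(\prod_l x_l\Bigr)\sum_\mu a_{\mu,t}\,v_\mu|_S .
\]
Here the $x_l$ are local equations of those $E_l$, $l\notin I$, that pass
through the point, and the $v_\mu$ are vector fields as in $(*)$. Extend the
coefficients $a_{\mu,t}$ smoothly and patch by a partition of unity. This
extends $\xi_t$ to a field on $Y$ that lies in $\ker dq_i$ along $E_i$ for
$i\in I$, and vanishes on $E_l$ for $l\notin I$. Its flow $\Psi_t$ is a marked
isotopy, and $g\circ\Psi_1$ is Nash on $S$. Each set $E_{I'}$ treated earlier
lies in some $E_l$ with $l\notin I$, so $g$ has not been changed on it.
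\end{proof}

\subsection{Removing the cells}

Every $T_0$-structure is said to be \emph{compatible} with every marking. In
the notation of Definition~\ref{def-adm}, a $T_j$-structure $\fs$ is
\emph{compatible} with a marking if $\fs'$ is compatible with it on the
complement of $Z$, and if near $Z$
\[
E_i=p^{-1}(E_i\cap Z),\qquad q_i=q_i\circ p\qquad\text{for all } i.
\]
This is a local condition. On a product of two manifolds, a structure pulled
back from one factor is compatible with a marking pulled back from the other.

\begin{proposition}\label{prop-real}
Let $Y$, $Y'$ be compact Nash manifolds with Nash markings, and let $\fs$ be a
$T_j$-structure on $Y$ compatible with the marking. Let $g\colon Y\to Y'$ be a
marked homeomorphism that is a diffeomorphism $Y_{\sigma(\fs)}\to Y'$. Then
there is a marked isotopy from $g$ to a blow-Nash homeomorphism.
\end{proposition}

\begin{proof}
For $j=0$ this is Lemma~\ref{lem-nash}. Let $j>0$, and use the notation of
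Definition~\ref{def-adm}. The map $(p,f)$ identifies a neighborhood of $Z$
with $Z\times B$, where $B\subset\R^k$ is a small ball. Put $Z'=g(Z)$ and
$f'=\chi\circ f\circ g^{-1}$. By the definition of $\sigma(\fs)$, the map
$(p\circ g^{-1},f')$ gives smooth product coordinates near $Z'$. In these
coordinates $g=\id\times\chi$, and both markings are pulled back from the
first factor. They induce markings of $Z$ and $Z'$: to verify $(*)$, restrict
the vector fields to $Z\times0$ and project them to $Z$. Let
$\beta\colon B\to[0,1]$ be a smooth function with compact support, equal to
$1$ near $0$.

\smallskip
\emph{Step 1. We may assume that $f$ and $f'$ are Nash near $Z$ and $Z'$.}
Choose a polynomial map $\tilde f$ that is $C^1$ close to $f$ on
$Z\times\operatorname{supp}\beta$. The formula
\[
\Psi_t(z,y)=\bigl(z,\;y+t\beta(y)(\tilde f(z,y)-y)\bigr)
\]
defines a smooth marked isotopy of $Y$, and $f\circ\Psi_1=\tilde f$ near
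$\Psi_1^{-1}(Z)$. Replace $g$ by $g\circ\Psi_1$ and $\fs$ by its pullback. The
same construction on $Y'$ gives an isotopy $\Psi_t'$, and we replace $g$ by
$(\Psi_1')^{-1}\circ g$. Now $Z$ and $Z'$ are Nash submanifolds with Nash
markings. We keep the notation and shrink $B$ and the support of $\beta$.

\smallskip
\emph{Step 2. We may assume that $g|_Z$ is Nash.}
The map $g|_Z\colon Z\to Z'$ is a marked diffeomorphism. By
Lemma~\ref{lem-nash}, there is a smooth marked isotopy $\gamma_t$ of $Z$ with
$\gamma_0=\id$ and $g\circ\gamma_1$ Nash. It extends to the marked isotopy
$(z,y)\mapsto(\gamma_{t\beta(y)}(z),y)$ of $Y$. Compose $g$ with its final map
and pull back $\fs$. This does not change the germs of $f$ and $f'$.

\smallskip
\emph{Step 3. Blowing up.}
Let $\pi\colon\hat Y\to Y$ be obtained by replacing $Z\times B$ with
$Z\times\nu^{-1}(B)$. Near $Z$ this is the fiber product of $\nu$ with the
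Nash submersion $f$. Hence $\pi$ is a composition of one or two blowings-up
along Nash submanifolds. We mark $\hat Y$ by the hypersurfaces $\pi^{-1}(E_i)$
with the maps $q_i\circ\pi$, and by the hypersurfaces $Z\times D$ with the
maps $\pi\colon Z\times D\to Z$, where $D$ runs over the smooth divisors of
$\nu^{-1}(0)$.

This is a Nash marking. Indeed, near $\pi^{-1}(Z)$ an intersection of marked
hypersurfaces has the form $(E_I\cap Z)\times D_L$, where $L$ is a set of new
divisors and $D_L$ is their intersection. If $L$ is empty, the kernel in $(*)$
is the sum of $TN$ and the corresponding kernel on $E_I\cap Z$. If $L$ is
nonempty, it is $TD_L$. In both cases the required vector fields come from the
two factors.

Define $\pi'\colon\hat Y'\to Y'$ in the same way from $f'$. On its new
divisors use the Nash maps $(g|_Z)^{-1}\circ\pi'$. Then $g$ lifts to a marked
homeomorphism $\hat g\colon\hat Y\to\hat Y'$, equal to $\id\times\hat\chi$
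near $\pi^{-1}(Z)$.

Since $\fa$ is $\iota$-invariant, its pullback to $P\times\R$ descends to
$N^\circ$. By Lemma~\ref{lem-chart}, it extends by the trivial structure to
all of $N$. In view of condition (3), this extends $\fs'$ to a
$T_{j-1}$-structure $\hat\fs$ on $\hat Y$. On $Z\times N^\circ$ this structure
is locally pulled back from $P$, while the marking is locally pulled back from
$Z\times\R$. Near the other points of $\pi^{-1}(Z)$ the structure is trivial.
So $\hat\fs$ is compatible with the marking. By condition (b), $\hat g$ is a
diffeomorphism $\hat Y_{\sigma(\hat\fs)}\to\hat Y'$.

By induction, there is a marked isotopy $\hat g_t$ from $\hat g$ to a
blow-Nash homeomorphism. For $z\in Z$, each $\hat g_t$ maps $\pi^{-1}(z)$ onto
$(\pi')^{-1}(g(z))$. The maps $\pi$, $\pi'$ are proper and have no other
nontrivial fibers. Therefore $\hat g_t$ descends to a marked isotopy
$g_t\colon Y\to Y'$, and $g_1$ is a blow-Nash homeomorphism.
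\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-key}]
By Lemma~\ref{lem-trans} and Proposition~\ref{prop-class}, $M$ has a
$T$-structure $\fs$ with $\theta(\sigma(\fs))=\theta(g)$. By (S2), $g$ is
isotopic to a diffeomorphism $M_{\sigma(\fs)}\to M'$. Apply
Proposition~\ref{prop-real} with empty markings.
\end{proof}

\section{Applications of Theorem~\ref{th-key}}\label{sec-4}

\subsection{Smoothings of odd order}

We call a diffeomorphism $\psi$ of $S^{k-1}$ \emph{symmetric} if it preserves
orientation and, for some splitting $\R^k=\R^a\times\R^b$ with $a\geq2$, it
commutes with $\iota$ and is the identity near the fixed set. Let
$\Gamma_k\subset\Theta_k$ be the subgroup generated by the spheres
$\Sigma_\psi$ with $\psi$ symmetric.

\begin{lemma}\label{lem-wedge}
Let $T$ be an admissible complex and $k\geq7$. There is an admissible complex
$T'=T\vee S^k\vee\dots\vee S^k$ such that the image of
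$\pi_k(T')\to\pi_k(\TO)=\Theta_k$ contains $\Gamma_k$.
\end{lemma}

\begin{proof}
A symmetric $\psi$ and the trivial structure $\fa$ form a cell datum, which
adds a wedge summand $S^k=\R^k\cup\{\infty\}$. The inclusion of this summand
underlies a structure on $S^k$ with $Z=\{0\}$. Its smoothing is standard away
from $0$, and has the weighted cone of $\psi$ as a chart at $0$. This is
$\Sigma_\psi$ up to orientation. By Proposition~\ref{prop-class},
$\Sigma_\psi$ lies in the image. Do this for a finite set of generators of
$\Gamma_k$.
\end{proof}

The main source of cell data is the following \emph{doubling}. Take
$(a,b)=(k,0)$ if $k$ is even, and $(a,b)=(k-1,1)$ if $k$ is odd. Then $a$ is
even, so $\iota$ preserves the orientation of $S^{k-1}$. Choose an open ball
$O\cong\R^{k-1}$ in $S^{k-1}$ that is disjoint from $\iota(O)$. A compactly
supported map, structure or homeomorphism on $\R^{k-1}$ can be placed on $O$,
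copied to $\iota(O)$, and extended trivially. The two copies have the same
orientation, so homotopy classes of maps and classes of twisted spheres are
multiplied by $2$. In particular,
\begin{equation}\label{eq-double}
2\Theta_k\subset\Gamma_k .
\end{equation}

We write $\pi_i(c)$ for the relative homotopy groups of $c\colon T\to\TO$.

\begin{proposition}\label{prop-approx}
For every $n$ there is an admissible complex $T$ such that $\pi_i(c)$ is a
finite $2$-group for all $i\leq n$.
\end{proposition}

\begin{proof}
For $n\leq6$ we can take a point, by (S3). Suppose that $T$ works for
$n=k-1\geq6$. The group
\[
K=\ker\bigl(\pi_{k-1}(T)\to\pi_{k-1}(\TO)\bigr)
\]
is finitely generated, since $T$ is a simply connected finite complex.

Let $\alpha\in K$. By Lemma~\ref{lem-trans}, $\alpha$ is represented by the
underlying map of a structure $\fs$ on $S^{k-1}=\R^{k-1}\cup\{\infty\}$ that
is trivial near $\infty$. By Proposition~\ref{prop-class} and (S2), there is
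an orientation-preserving diffeomorphism
$\varphi\colon S^{k-1}_{\sigma(\fs)}\to S^{k-1}$. The smoothing is standard
near $\infty$, so by the disc theorem we can take $\varphi$ to be the identity
there. Doubling the pair $(\fs,\varphi)$ gives a cell datum whose attaching
map represents $2\alpha$.

Attach these cells for a finite set of generators of $K$, and then add
$k$-spheres as in Lemma~\ref{lem-wedge}. We get an admissible complex $T'$
with a map $c'$ extending $c$ up to homotopy. Only $k$-cells were added, so
$\pi_i(c')=\pi_i(c)$ for $i<k$. The kernel of $c'$ on $\pi_{k-1}$ is $K/2K$.
By \eqref{eq-double}, its cokernel on $\pi_k$ is a quotient of
$\Theta_k/2\Theta_k$. Hence $\pi_k(c')$ is a finite $2$-group.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-odd}]
Let $F$ be a CW model of the homotopy fiber of the localization
$\TO\to(\TO)_{(2)}$. It is simply connected and its homotopy groups are finite
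of odd order. The same is then true of its reduced homology groups. The group
$[M,(\TO)_{(2)}]$ is a finite $2$-group, so $\theta(g)$ maps to zero in it.
Thus $\theta(g)$ factors through the $n$-skeleton of $F$.

Take $T$ as in Proposition~\ref{prop-approx}. The obstructions to lifting
$F\to\TO$ to $T$ over the $n$-skeleton lie in the groups $H^i(F;\pi_i(c))$,
$1\leq i\leq n$, and these vanish. So $\theta(g)$ factors through $c$, and
Theorem~\ref{th-key} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-pont}]
Let $C$ be obtained by attaching an $8$-cell to $S^7$ by a map of degree $7$.
Milnor \cite[\S9]{Mi2} found a vector bundle $\xi$ on $C$ with
$p_2(\xi)\neq0$ that is stably trivial as a topological microbundle. Its
stable class therefore comes from some $x\in[C,\TO]$. The reduced homology of
$C$ is $7$-torsion, so $x$ has odd order.

Let $M$ be the boundary of a smooth regular neighborhood of $C$ in a Euclidean
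space of large dimension. Then $M$ is stably parallelizable, and the
projection $M\to C$ induces an injection on $H^8$. By (S2), the pullback of
$x$ is the invariant of a smoothing $M'$ of $M$. The stable tangent bundle of
$M'$ is the pullback of $\pm\xi$, so $p_2(M')\neq0$. Give $M$ and $M'$ Nash
structures and apply Theorem~\ref{th-odd}.
\end{proof}

\subsection{Milnor and Kervaire spheres}

\begin{proposition}\label{prop-bp}
For $n\geq7$ we have $bP_{n+1}\subset\Gamma_n$.
\end{proposition}

\begin{proof}
The group $bP_{n+1}$ is zero for even $n$. It is generated by the Kervaire
sphere if $n\equiv1\pmod 4$, and by the Milnor sphere if $n\equiv3\pmod 4$
\cite{KM}.

\smallskip
\emph{Case 1: $n=2m+1$ with $m$ even.}
We recall Milnor's plumbing pairing \cite{Mi1,La}. Let
$\tau\colon\R^m\to SO(m)$ be smooth with compact support, and put
\[
A(x,y)=(x,\tau(x)y),\qquad B(x,y)=(\tau(y)x,y)\qquad\text{on }\R^m\times\R^m.
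\]
The commutator $\psi=[A,B]$ has compact support, so it is a diffeomorphism of
$S^{2m}$. Up to orientation, $\Sigma_\psi$ is the boundary of the plumbing of
two copies of the disc bundle over $S^{m+1}$ classified by the image of $\tau$
in $\pi_m(SO(m+1))$. If this is the tangent bundle, $\Sigma_\psi$ is the
Kervaire sphere.

Identify $\R^m$ with $\CB^{m/2}$. Let $\lambda$ be a smooth function equal to
$0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Let $\tau(x)$ multiply the
line $\CB x$ by $e^{2\pi i\lambda(|x|)}$ and fix its orthogonal complement.
This is the usual characteristic map of the bundle $U(m/2+1)\to S^{m+1}$, so
it gives the tangent bundle of $S^{m+1}$.

Since $\tau(-x)=\tau(x)$, both $A$ and $B$ commute with $(x,y)\mapsto(-x,y)$.
Both preserve $|x|$ and $|y|$, and therefore $\psi$ is supported in
$\{1\leq|x|,|y|\leq2\}$. Under stereographic projection the involution becomes
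$\iota$ with $(a,b)=(m,m+1)$. Thus $\psi$ is symmetric.

\smallskip
\emph{Case 2: $n\equiv3\pmod 4$.}
Take $(a,b)=(n-1,1)$. The equatorial band
$\tilde V=S^{n-2}\times[0,1]\subset S^{n-1}$ has quotient
$V=\R\PB^{n-2}\times[0,1]$ by $\iota$. This is an orientable manifold with
boundary, with fundamental group $\Z/2$.

By \cite[Theorem~13A.1]{Wa}, the group $L_{n+1}(\Z[\Z/2])$ is isomorphic to
$\Z\oplus\Z$, by means of one eighth of the signature and one eighth of the
signature of the double cover. Choose an element whose double cover has
signature $8$. By Wall's realization theorem \cite[Theorem~5.8]{Wa}, it is the
obstruction of a normal cobordism, relative to the boundary, from the identity
of $V\times[0,1]$ to a homotopy equivalence $W\to V\times[0,1]$ that is a
diffeomorphism on the boundary.

The Whitehead group of $\Z/2$ vanishes. By the $s$-cobordism theorem, there is
a diffeomorphism $V\times[0,1]\to W$ that is the identity near
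$V\times0\cup\partial V\times[0,1]$. On $V\times1$ it restricts to a
diffeomorphism of $V$ that is homotopic to the identity relative to
$\partial V$. This lifts to a diffeomorphism $\psi$ of $\tilde V$ that
commutes with $\iota$ and is the identity near both boundary components.
Extended by the identity, $\psi$ is a symmetric diffeomorphism of $S^{n-1}$.

Now pass to double covers, and write
\[
S^n=\bigl(S^{n-2}\times[0,1]^2\bigr)\cup
\bigl(D^{n-1}\times\partial[0,1]^2\bigr).
\]
Let $\Sigma$ be obtained by replacing the first piece with the double cover of
$W$. Then $\Sigma$ is the result of regluing $S^n$ by $\psi^{\pm1}$ along
$\tilde V\times1$. This band is the equatorial band in the boundary of the
ball $D^{n-1}\times[0,1]\times1$, so $\Sigma=\pm\Sigma_\psi$. On the other
hand, the double cover of the normal cobordism extends by a product over the
second piece. It gives a normal cobordism of signature $8$ from $S^n$ to
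$\Sigma$. Hence $\Sigma$ is the Milnor sphere up to orientation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-spheres}]
Choose an orientation-preserving homeomorphism $g\colon S^n\to\Sigma$. By
(S3), \eqref{eq-double} and Proposition~\ref{prop-bp}, we have
$\theta(g)\in\Gamma_n$. Now apply Lemma~\ref{lem-wedge} and
Theorem~\ref{th-key}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-seven}]
We have already noted that (a) implies (b). In dimensions at most $6$, PL
homeomorphic smooth manifolds are diffeomorphic. In dimension $7$, the
invariant of a PL homeomorphism factors through the $6$-connected space
$\mathrm{PL}/\mathrm{O}$ \cite{HM}, and hence through a wedge of $7$-spheres.
Since $\Theta_7=bP_8=\Gamma_7$, Lemma~\ref{lem-wedge} shows that it factors
through an admissible complex. Theorem~\ref{th-key} gives (a).
\end{proof}

\section{Curve-rational homeomorphisms}\label{sec-5}

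Let $S=S^7$ be the unit sphere in $\HB^2$, with standard basis $e_1$, $e_2$,
and write $u^*v=\bar u_1v_1+\bar u_2v_2$. The group $\HB^\times$ acts on $S$
isometrically by $u\mapsto quq^{-1}$. It acts freely on
$S\times(\HB^2\setminus0)$ by
\[
q\cdot(u,v)=(quq^{-1},qv).
\]
The quotient $E$ is compact. It is covered by the charts $v_1=1$ and $v_2=1$,
both isomorphic to $S\times\HB$. Consider the invariant functions
\[
\bar v_iv_j/|v|^2,\qquad \bar v_iu_lv_j/|v|^2,\qquad i,j,l\in\{1,2\}.
\]
In the chart $v_i=1$ the coordinates are recovered by dividing some of these
functions by $|v_i|^2/|v|^2$, and the two denominators have sum $1$. So these
functions embed $E$ as a nonsingular real algebraic set.

For an equivariant regular map $\rho\colon S\to S$, put
\[
X_\rho=\{[u,v]\in E : \rho(u)^*v=0\}.
\]
The equation is invariant, and $v\mapsto\rho(u)^*v$ is a surjective linear
map. Hence $X_\rho$ is a compact nonsingular real algebraic set of dimension
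$7$. For $\rho=\id$, normalizing $|v|=1$ presents $X_\rho$ as the
Gromoll--Meyer quotient of $Sp(2)$. This is a generator of
$\Theta_7\cong\Z/28$ \cite{GM,DPR}.

\begin{lemma}\label{lem-homeo}
Suppose that $A=\rho^{-1}(-e_1)$ is a finite set of fixed points of the
action. Then there is a homeomorphism $h_\rho\colon X_\rho\to S$ that is a
biregular isomorphism over $S\setminus A$. Suppose, in addition, that $\rho$
is a local diffeomorphism at the points of $A$, with the same local degree at
each. Then $X_\rho$ is diffeomorphic to the connected sum of $|A|$ equally
oriented copies of $X_{\id}$.
\end{lemma}

\begin{proof}
For $w\in S\setminus\{-e_1\}$ put
\[
s(w)=e_2-(w+e_1)(1+\bar w_1)^{-1}\bar w_2 .
\]
This is a regular map, and $s(qwq^{-1})=qs(w)q^{-1}$. Since
$w^*(w+e_1)=1+\bar w_1$, we have $w^*s(w)=0$. The first coordinate of $s(w)$
vanishes only if $w_2=0$, and then $s(w)=e_2$. So $s(w)\neq0$.

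If $[u,v]\in X_\rho$ and $u\notin A$, it follows that $v=s(\rho(u))t$ for a
unique $t\in\HB^\times$, which depends regularly on $(u,v)$. In the
coordinates $(u,t)$ the action reads $q\cdot(u,t)=(quq^{-1},qt)$. Therefore
\[
h_\rho[u,v]=t^{-1}ut
\]
is a biregular isomorphism from this part of $X_\rho$ onto $S\setminus A$,
with inverse $u\mapsto[u,s(\rho(u))]$.

For $a\in A$, the pairs $(a,v)$ with $\rho(a)^*v=0$ are those with $v_1=0$.
They form a single orbit $x_a$, and we put $h_\rho(x_a)=a$. As $a$ is fixed
by conjugation, $|t^{-1}ut-a|=|u-a|$. Thus $h_\rho$ is continuous at $x_a$.
Being a continuous bijection of compact spaces, it is a homeomorphism.

Transport the smooth structure of $X_\rho$ to $S$ by $h_\rho$. It is standard
outside $A$. Under the additional assumption, $\rho$ maps a small invariant
ball around $a$ diffeomorphically onto a neighborhood of $-e_1$. Then
$[u,v]\mapsto[\rho(u),v]$ is a local diffeomorphism $X_\rho\to X_{\id}$ at
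$x_a$, and by equivariance
\[
h_{\id}[\rho(u),v]=\rho(h_\rho[u,v]).
\]
So at each $a\in A$ the smoothing is the pullback by $\rho$ of the smoothing
defined by $X_{\id}$ at $-e_1$. Each point of $A$ therefore contributes a
connected summand $X_{\id}$, oriented according to the local degree of $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-rat}]
Stereographic projection from $-e_1$ identifies $S$ with
$\R^7\cup\{\infty\}$. The action on $\R^7$ is orthogonal and fixes a line
pointwise. Choose distinct points $a_1,\dots,a_d$ on this line and put
\[
\rho(x)=\sum_{j=1}^d\frac{x-a_j}{|x-a_j|^2}.
\]
This map is equivariant. In the coordinate $w=x/|x|^2$ at $\infty$, its $j$th
term is
\[
\frac{w-|w|^2a_j}{1-2\langle a_j,w\rangle+|a_j|^2|w|^2},
\]
so $\rho$ is regular at $\infty$, with value $0$. Near $a_j$ write $y=x-a_j$
and $\rho=y/|y|^2+b$ with $b$ regular. Then
\[
\frac{\rho}{|\rho|^2}
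=\frac{y+|y|^2b}{1+2\langle y,b\rangle+|y|^2|b|^2}=y+O(|y|^2).
\]
Hence $\rho\colon S\to S$ is regular, the preimage of $\infty=-e_1$ is
$\{a_1,\dots,a_d\}$, and $\rho$ is a local diffeomorphism of the same local
degree at each $a_j$.

By Lemma~\ref{lem-homeo}, the sets $X_\rho$ for $d=1,\dots,28$ represent all
elements of $\Theta_7$, and $h_\rho$ is a homeomorphism that is biregular
outside finite sets. Both $h_\rho$ and its inverse are thus continuous and
hereditarily rational, and composition with them preserves the class of
continuous hereditarily rational functions. By \cite[Theorem~1.7]{KKK}, this
is the class of curve-rational functions.
\end{proof}

\end{document}
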